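# Kähler–Einstein submanifolds of complex projective space are Fano

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Kähler–Einstein metric induced by a holomorphic immersion into a finite-dimensional complex projective space has positive Einstein constant. No completeness, symmetry, dimension or codimension hypothesis is needed. This solves Problem 1.4 of Arezzo–Li–Loi, who had excluded the Ricci-flat case.

## 1. Results

Give $\mathbb P^N$, $N<\infty$, the form $\omega_{FS}=i\partial\bar\partial\log|x|^2$. Consider a complex submanifold whose induced metric satisfies $\operatorname{Ric}\omega=\lambda\omega$. The following was known.

* In codimension at most two these submanifolds are classified, and $\lambda>0$ (Smyth, Chern, Tsukada; see [Ts]).
* Hulin proved that every germ extends to a complete, injectively immersed Einstein submanifold [H1], and that $\lambda>0$ in the compact case [H2]. The constant $\lambda$ is rational [H1, LM].
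* Arezzo, Li and Loi [ALL, Theorem 1.2 and Lemma 4.4] proved that complete immersed complex $n$-folds with a uniform lower scalar curvature bound subconverge to another such manifold. The convergence is pointed Gromov–Hausdorff and locally smooth. They deduced $\lambda\ne0$ and asked whether always $\lambda>0$ [ALL, Problem 1.4].
* Salis [Sa] proved in November 2026 that $\lambda>0$ if there is a nonzero local real-holomorphic Killing field. The general case $\lambda<0$ is left open there.
* Caibăr and Loi [CL] showed that the compact surfaces are the Veronese embeddings of $\mathbb P^2$ and the $(m,m)$ Segre–Veronese embeddings of $\mathbb P^1\times\mathbb P^1$.

**Theorem 1.** *Let $\mathcal M$ be a connected complex manifold of dimension $n\ge1$, and let $\phi:\mathcal M\to\mathbb P^N$ be a holomorphic immersion. If $\omega=\phi^*\omega_{FS}$ satisfies $\operatorname{Ric}\omega=\lambda\omega$, then $\lambda>0$. Consequently $\phi(\mathcal M)$ is an open subset of a smooth Fano subvariety of $\mathbb P^N$.*

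The last assertion follows from $\lambda>0$ by Hulin's extension theorem (Calabi's classification [Ca] if $n=1$) and the theorems of Myers and Chow.

For Einstein manifolds, the compactness theorem of [ALL] therefore needs no curvature bound and no base points.

**Corollary 2.** *Fix $n$ and $N$.*

*(a) Every sequence of complete connected Kähler–Einstein $n$-folds with holomorphic isometries into $\mathbb P^N$ subconverges, in the unpointed Gromov–Hausdorff sense, to a compact one. Only finitely many degrees and Einstein constants occur.*

*(b) Let $\lambda\in\mathbb R$. A complete connected noncompact Kähler manifold with $|\operatorname{Ric}\omega-\lambda\omega|\to0$ at infinity has no holomorphic isometry into $\mathbb P^N$.*

*(c) Every germ of a Kähler–Einstein surface in $\mathbb P^N$ is unitarily congruent to a germ of a Veronese surface or of an $(m,m)$ Segre–Veronese surface.*

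*Proof.* (a) Theorem 1 and the Gauss equation give $0<\lambda_j\le n+1$. By [ALL], a subsequence has a pointed limit which is Einstein with constant $\lim\lambda_j$. This constant is positive by Theorem 1. Thus the Einstein constants are bounded away from zero, so diameters and volumes are bounded. Finally, the product of $\lambda$ and the degree is an integer.

(b) A pointed limit along a divergent sequence would be complete, noncompact and Einstein, contradicting Theorem 1 and Myers' theorem.

(c) Combine Theorem 1 with [CL]. ∎

We do not settle the stronger conjecture that all these submanifolds are homogeneous.

**Outline.** We pass to a smooth projective variety inside the Zariski closure of the germ. It carries a nonsingular foliation all of whose leaves are Zariski dense. As in [H2], we aim to show that the Jacobian of the Bochner coordinates $z$ has a pole. Hulin's volume argument is unavailable because the leaves need not be compact. Instead we let $z\to\infty$ and prove that some limit of the fibres of $z$ remains transverse to the foliation.

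**Conventions.** A *closed field* is an algebraically closed field of finite transcendence degree over $\mathbb C$. Derivations are $\mathbb C$-linear, and $\Omega_E=\Omega_{E/\mathbb C}$. For $E\subset U$, the span $U\Omega_E$ is the kernel of $\Omega_U\to\Omega_{U/E}$. A subspace $P\subset\Omega_U$ is *integrable* if $dP\subset P\wedge\Omega_U$. It is *defined over $E$* if it has a basis in $\Omega_E$. We write $\mathcal L_D$ for the Lie derivative.

## 2. Reduction to a theorem on foliations

A *minimal foliation* on a connected projective manifold $X$ is an involutive subbundle $\mathcal F\subset TX$ such that no proper nonempty closed subvariety is a union of leaves.

**Theorem 3.** *Let $\mathcal F$ be a minimal foliation of rank $n\geq1$ on $X$, with rational frame $\delta_1,\dots,\delta_n$. Put $F=\overline{\mathbb C(X)}$. Let $L$ be a closed field with commuting derivations $\partial_1,\dots,\partial_n$, and let $U$ be an algebraic closure of the fraction field of $F\otimes_{\mathbb C}L$. Extend the derivations to $U$ by $\delta_iL=0$ and $\partial_iF=0$. For $h\in U^\times$ put*
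$$z_j=\partial_jh/h,\qquad \Delta=\det(\delta_iz_j).$$
*If $\Delta\neq0$, there is a valuation $v$ of $U$, trivial on $F$ and on $L$, with $v(\Delta)<0$.*

*Proof that Theorem 3 implies Theorem 1.* Suppose $\lambda\le0$ and write $n+1-\lambda=b/c$ with positive integers $b,c$. Replace $\mathcal M$ by a coordinate ball and lift $\phi$ to $f:\mathcal M\to\mathbb C^{N+1}\setminus0$. Following [H1], we use the Gauss map. It is represented by $G=f\wedge f_1\wedge\dots\wedge f_n$, where the $f_i$ are the partial derivatives. Since $\det(g_{i\bar j})=|G|^2/|f|^{2(n+1)}$, the Einstein equation says
$$i\partial\bar\partial\log|G^{\otimes c}|^2=i\partial\bar\partial\log|f^{\otimes b}|^2 .$$
By Calabi's rigidity theorem [Ca], $[G^{\otimes c}]=[Af^{\otimes b}]$ for a linear isometry $A$ defined on the span of the values of $f^{\otimes b}$.

Let $X$ be the Zariski closure of $\phi(\mathcal M)$. The map $[x]\mapsto[Ax^{\otimes b}]$ is a morphism on all of $X$. By density, it takes values in the $c$-th Veronese image of the Grassmannian. So the Gauss map extends to a morphism $\gamma:X\to\operatorname{Gr}(n+1,N+1)$, and $x\in\gamma([x])$.

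The spaces $\operatorname{Hom}(\mathbb Cx,\gamma([x])/\mathbb Cx)$ form a rank $n$ subbundle $\mathcal F\subset T\mathbb P^N|_X$. Its sections annihilate the ideal of $X$ and are closed under brackets, because both statements hold along the dense set $\phi(\mathcal M)$.

Replace $X$ by a minimal nonempty closed subvariety to which $\mathcal F$ is tangent. Local flows preserve irreducible components and singular loci. Hence the new $X$ is smooth and connected, and $\mathcal F$ is a minimal foliation on it.

Choose rational homogeneous coordinates $x\in\mathbb C(X)^{N+1}$. Choose a commuting rational frame $\delta_i$ of $\mathcal F$, for example the frame dual to the leafwise differentials of $n$ suitable functions. Then
$$(x\wedge\delta_1x\wedge\dots\wedge\delta_nx)^{\otimes c}=u\,Ax^{\otimes b},\qquad u\in\mathbb C(X)^\times .$$
Let $L,\partial_i,y,u'$ be the complex conjugates of $F,\delta_i,x,u$, and put $h=\sum x_jy_j\in F\otimes L$. This element is nonzero, since its restriction to the diagonal is $|x|^2$. Pair the last identity with its conjugate. Since $A$ is an isometry and
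$$\det\begin{pmatrix}h&\partial_jh\\ \delta_ih&\delta_i\partial_jh\end{pmatrix}=h^{n+1}\Delta,$$
we obtain
$$\Delta^c=uu'\,h^{-c\lambda}.$$
A valuation trivial on $F$ and $L$ has $v(h)\ge0$, hence $v(\Delta)\ge0$. This contradicts Theorem 3. ∎

The rest of the paper proves Theorem 3. Put $\mathcal N=TX/\mathcal F$, of rank $q$.

## 3. The transverse structure

### Modules

A *module* is a holomorphic vector bundle on $X$ with a flat holomorphic connection along $\mathcal F$. Locally it is the pull-back of a bundle on a transversal. Examples are $\mathcal N$ with the Bott connection and its bundles $J^k\mathcal N$ of transverse jets. The *tensor spaces* $H^{\otimes a}\otimes H^{*\otimes b}$ of a module $H$ are modules too.

A morphism of modules has constant rank, since its degeneracy loci are closed subvarieties made of leaves. Modules therefore form an abelian category in which every object has finite length. A *factor* of a module means a Jordan–Hölder factor. We write $H_F$, $H_U$ for the generic fibre with scalars extended.

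**Lemma 4.** *After replacing $X$ by a connected finite étale cover, every subspace of $\mathcal N^*_F$ stable under the Bott connection is the generic fibre of a submodule.*

*Proof.* The connection lifts $\mathcal F$ to a $GL_q$-invariant algebraic foliation on the frame bundle of $\mathcal N^*$. Let $Y$ be a minimal nonempty closed invariant subvariety. It is smooth and irreducible, and has no nonconstant rational first integral. Its image in $X$ is a constructible union of leaves, hence all of $X$. Each translate $Yg$ is equal to $Y$ or disjoint from it. Thus $Y\to X$ is a principal bundle under the stabilizer $\Gamma$ of $Y$.

Replace $X$ by $Y/\Gamma^\circ$. The foliation remains minimal, and $\Gamma$ becomes connected.

Let $P\subset\mathcal N^*_F$ be stable. On the irreducible variety $Y_F$, the map $e\mapsto e^{-1}P$ takes values in a Grassmannian of $\mathbb C^q$. Its coordinates are first integrals algebraic over $\mathbb C(Y)$, so they are constant. Its value is thus a $\Gamma$-invariant subspace of $\mathbb C^q$, which defines the required submodule. ∎

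We make this replacement, which does not change $F$.

For a submodule $M\subset\mathcal N^*\subset\Omega_X$, let $M^\perp\subset TX$ be its annihilator. Call $M$ *normal* if it is integrable and all submodules of its tensor spaces are stable under the Bott connection of the larger foliation $M^\perp$. The module $\mathcal N^*$ is normal. We shall use two facts:

$$\text{normal}\cap\text{integrable is integrable},\qquad \text{normal}\cap\text{normal is normal}.\tag{1}$$

To see this, write $(M\cap M')^\perp=M^\perp+M'^\perp$. If $M$ is normal, brackets with $M^\perp$ preserve this sum. The sum is then involutive as soon as $M'^\perp$ is. If both are normal, submodules of tensor spaces of $M\cap M'$ are stable under both summands, being subquotients of tensor spaces of $M$ and of $M'$.

### Fields of definition

Let $E\subset F$ be a closed field and $H$ a vector bundle on $X$. In the next two definitions, morphisms are those induced by the inclusions of fields.

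* $H$ *descends to $E$* if there are morphisms of projective manifolds $X\leftarrow Y\to B$, with $\mathbb C(Y)\subset F$ and $\overline{\mathbb C(B)}=E$, such that $H|_Y$ is pulled back from $B$.
* A *model over $E$* is a smooth projective $E$-variety $R$, with $\mathbb C(X)\subset E(R)\subset F$, for which $R\to X$ is a morphism. We say $H$ is *trivial over $E$* if $H|_R$ is trivial for some model $R$.

Triviality persists when $E$ is enlarged. Finitely many bundles that are trivial over $E$ are trivial on a common model.

**Lemma 5.** *Let $U$ be any closed field.*

*(a) Let $E$ be the field of constants of a set of derivations of $U$. A subspace $P\subset U\Omega_E$ stable under their Lie derivatives is defined over $E$. In particular, for any closed subfield $E$, an integrable subspace of $U\Omega_E$ is defined over $E$.*

*(b) Let $E=E_1\cap\dots\cap E_r$ be an intersection of closed subfields. An integrable subspace $P$ contained in every $U\Omega_{E_i}$ is contained in $U\Omega_E$.*

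*(c) In (b), take $U=F$. A bundle $H$ that descends to every $E_i$ is trivial over $E$.*

*Proof.* (a) On $U\otimes_E\Omega_E$ we have $\mathcal L_D=D\otimes1$. So the coefficients of a reduced echelon basis of $P$ are constants. For the second assertion use $\operatorname{Der}(U/E)$ and $\mathcal L_D\mu=\iota_Dd\mu$.

(b), (c) We use Campana's chain argument. Choose a projective manifold $Y$ with $\overline{\mathbb C(Y)}=U$, and morphisms with connected fibres $p_i:Y\to B_i$ and $p:Y\to B$ representing $E_i$ and $E$. We may assume that $P$, respectively $H$, is pulled back from each $B_i$.

Fix a very general $y\in Y$. Call an irreducible subvariety $Z\ni y$ *good* if $P$ vanishes on it, respectively if $H$ is trivial on some projective variety surjecting onto it. Let $Z_i\supset Z$ be the closure of the union of the smooth fibres of $p_i$ meeting $Z$. It is irreducible. It is good if $Z$ is, because $p_i(Z_i)=p_i(Z)$.

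A good $Z$ of maximal dimension thus equals every $Z_i$. So it is invariant under the foliation generated by the fibres of the $p_i$. The field of rational first integrals of that foliation is $\mathbb C(Y)\cap E$. The Zariski closure of a very general leaf is a fibre of the map defined by the rational first integrals [Bo]. Therefore $Z$ contains the fibre of $p$ through $y$.

This proves (b). In (c), it shows that $H$ is trivial on a generically finite cover of a very general fibre of $p$. That fibre is isomorphic to the geometric generic fibre over a countable field of definition of the data, which proves (c). ∎

For a factor $W$ of $\mathcal N^*$, let $F_W$ be the intersection of all closed subfields of $F$ to which $W$ descends. It equals a finite subintersection, by transcendence degree. Lemma 5(c) gives

$$W\text{ is trivial over }F_W.\tag{2}$$

A *special pair* $(P,E)$ consists of an integrable submodule $P\subset\mathcal N^*$ and a closed field $E\subset F$, such that $P_F\subset F\Omega_E$ and all subquotients of tensor spaces of $P$ descend to $E$.

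The next lemma says that tangencies with a foliation come from algebraic quotients. Its use of Lie derivatives follows Ax [Ax].

**Lemma 6.** *Let $U$ be any closed field containing $F$, let $K\subset U$ be a closed subfield, and let $M\subset\mathcal N^*$ be normal. Put*
$$\mathcal G=\{D\in\operatorname{Der}(U/K):D\perp M_U\}.$$
*Let $K'$ be the field of constants of $\mathcal G$, and put $E=K'\cap F$. Then there is a special pair $(P,E)$, with $P$ normal, such that $P_U=M_U\cap U\Omega_{K'}$. Moreover $P_U$ and $U\Omega_E$ have the same image in $\Omega_{U/K}$.*

*Proof.* Define $P_U$ by the stated formula. The operators $\mathcal L_D$, $D\in\mathcal G$, preserve both $M_U$ and $U\Omega_{K'}$. By Lemma 5(a), $P_U$ has a basis of forms $\mu\in\Omega_{K'}$. Each $d\mu$ lies in $\bigwedge^2U\Omega_{K'}$ and vanishes modulo $M_U$. Since $U\Omega_{K'}/P_U$ injects into $\Omega_U/M_U$, it vanishes modulo $P_U$. So $P_U$ is integrable.

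As $P_U$ lies in both $U\Omega_F$ and $U\Omega_{K'}$, Lemma 5 shows that it is defined over $E$. Integrability implies stability under the Bott connection of $\mathcal F$. By Lemma 4, $P_U$ comes from a submodule $P$.

We have $U\Omega_{K'}\subset\mathcal G^\perp=M_U+U\Omega_K$, and hence $U\Omega_{K'}=P_U+U\Omega_K$. Together with $P_U\subset U\Omega_E\subset U\Omega_{K'}$, this proves the last assertion.

Fix a basis of $P_F$ in $\Omega_E$, and let $H$ be a submodule of a tensor space of $P$. Since $M$ is normal, $H$ is stable under $M^\perp$. So $H_U$ is stable under $\mathcal G$. In the fixed basis, its reduced echelon coefficients therefore lie in $K'\cap F=E$. Thus $H$ is defined over $E$, and is stable under $\operatorname{Der}(F/E)$. Since $P_F=M_F\cap F\Omega_E$, we have $P_F^\perp=M_F^\perp+\operatorname{Der}(F/E)$. Hence $P$ is normal.

It remains to prove that a subquotient $H_1/H_2$ descends. Choose $X\leftarrow Y\xrightarrow{p}B$ representing $E$, with connected fibres, such that the basis and $H_1,H_2$ are defined over $\mathbb C(B)$. After a finite extension and blow-ups, $p$ has a rational section in general position which induces a morphism $s:B\to X$. The fixed basis gives a rational isomorphism
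$$P|_Y\dashrightarrow p^*s^*P.$$

A general fibre of $p$ maps into a leaf of $P^\perp$, and the basis is parallel along it. So this isomorphism is parallel transport along any path in the fibre. The fibres of $p$ have uniformly bounded intrinsic diameter, as do the connected fibres of any semialgebraic map on a compact set [Te]. Since $X$ is compact, transport along a leafwise path of length $\ell$ has norm at most $e^{C\ell}$.

The isomorphism and its inverse are therefore bounded, and extend to all of $Y$. The extension carries $H_j|_Y$ to $p^*s^*H_j$ generically, hence everywhere. ∎

**Lemma 7.** *For every factor $W$ of $\mathcal N^*$ there is a normal submodule $M_W\subset\mathcal N^*$ such that:*

*(i) $W$ is not a factor of $M_W$;*

*(ii) $P\subset M_W$ for every special pair $(P,E)$ with $F_W\not\subset E$.*

*Proof.* We use transverse infinitesimal automorphisms, in the manner of Singer and Gromov. Let $\mathfrak g_x$ be the Lie algebra of formal vector fields on a transversal at $x$ that preserve all submodules of all tensor spaces of $\mathcal N$. Let $\mathfrak g^k\subset J^k\mathcal N$ be the submodule of $k$-jets preserving them to order $k-1$. It is cut out by finitely many of them, and $\mathfrak g_x=\varprojlim\mathfrak g^k_x$.

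*The map $\mathfrak g^k\to\mathcal N$ is onto.* In a transverse chart, the $(k-1)$-jet at $x$ of these finitely many subbundles is a point of an algebraic variety. The algebraic group of $k$-jets of coordinate changes acts on this variety. The points $x$ whose jet lies in a given orbit closure form a closed analytic union of leaves. By minimality this set is empty or all of $X$. So all the jets lie in one orbit.

Consequently there is a holomorphic family of local biholomorphisms $\varphi_t$ of the transversal, with $\varphi_0=\mathrm{id}$ and $\varphi_t(0)=t$, carrying the jet at $0$ to the jet at $t$. Differentiating in $t$ gives surjectivity. An inverse sequence of nonempty finite-dimensional affine spaces has nonempty limit, so $\mathfrak g_x\to\mathcal N_x$ is onto too.

*Definition of $M_W$.* Let $\mathfrak a_x\subset\mathfrak g_x$ be the ideal of fields annihilated by all the modules $P$ in (ii). Let $\mathfrak a^k\subset\mathfrak g^k$ be the common kernel of the corresponding maps to $J^k(P^*)$. The images of $\mathfrak a^k$ in $\mathcal N$ decrease to a submodule $C_W$. The same inverse limit argument shows that its fibre at $x$ is the set of values of $\mathfrak a_x$. Let $M_W$ be the annihilator of $C_W$. Then (ii) holds.

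*Normality.* Every $u\in\mathfrak a_x$ is a formal section of $C_W$. Otherwise, choose $u$ whose class modulo $C_W$ has the least vanishing order; this order is positive. The algebra $\mathfrak g_x$ preserves $C_W$ and maps onto $\mathcal N_x$. So some bracket $[w,u]\in\mathfrak a_x$ has smaller order, a contradiction. Thus $C_W$ is formally generated by vector fields preserving all the submodules in question, and $M_W$ is normal.

*Proof of (i).* For large $k$, the module $\mathcal N/C_W$ is a quotient of $\mathfrak g^k/\mathfrak a^k$. The latter embeds in a finite sum of modules $J^k(P^*)$, with $P$ as in (ii). Take transverse coordinates $(t',t'')$ with $P=\langle dt'\rangle$. The $t'$-components of an element of $\mathfrak g^k$ depend only on $t'$. So the image in $J^k(P^*)$ lies in a module with graded pieces $S^jP\otimes P^*$, $0\le j\le k$.

Every factor of $M_W$ therefore descends to some field $E$ not containing $F_W$. By the definition of $F_W$, this factor is not $W$. ∎

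We keep the notation $C_W\subset\mathcal N$ for the annihilator of $M_W$.

## 4. Forms with unipotent coefficients

A vector bundle is *unipotent* if it is an iterated extension of trivial bundles. A form *vanishes on* a subvariety if its pull-back to the smooth locus is zero. It then vanishes on every smaller subvariety, by resolution and generic smoothness.

**Lemma 8.** *Let $R$ be a complex projective manifold, $H$ a unipotent bundle, and $\sigma\in H^0(R,\Omega_R^m\otimes H)$. If $\sigma$ vanishes on a closed algebraic subset $Z$, then it vanishes on all projective subvarieties contained in some Euclidean neighbourhood of $Z$.*

*Proof.* We first construct a flat connection on $H$, a special case of a construction in [Si]. Suppose a bundle on a compact Kähler manifold has the form $(\underline{\mathbb C}^r,\bar\partial+A)$, with $A$ strictly upper triangular and $\partial A=0$. Then $\partial$ anticommutes with $\bar\partial+A$. The inclusion of complexes of smooth $\mathbb C^r$-valued forms
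$$(\ker\partial,\ \bar\partial+A)\hookrightarrow(\mathcal A^{p,\bullet},\ \bar\partial+A)\tag{3}$$
is a quasi-isomorphism. For $A=0$ this is the $\partial\bar\partial$-lemma, and the general case follows from the five lemma.

In particular, extension classes have $\partial$-closed representatives. By induction on the rank, $H$ has the above form. So $\nabla=d+A$ is a flat holomorphic connection on $H$.

By (3), $\nabla\sigma=0$. Also by (3), on any projective manifold $Y$ mapping to $R$, every Dolbeault class with values in $H$ has a $\nabla$-closed representative of pure type. The Hodge–de Rham spectral sequence thus degenerates, and
$$H^0(Y,\Omega^m_Y\otimes H)\longrightarrow H^m(Y,H^\nabla)\quad\text{is injective.}\tag{4}$$

We may assume $Z\neq R$. Take a resolution $\mu:R'\to R$, an isomorphism outside $Z$, such that $D=\mu^{-1}Z$ is a simple normal crossing divisor. The form $\mu^*\sigma$ vanishes on $D$. So it is a closed section of $\Omega^\bullet_{R'}(\log D)(-D)\otimes H$, the complex computing $H^\bullet(R',D;H^\nabla)$. Its class is therefore zero on $D$, and on a neighbourhood retracting onto $D$.

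That neighbourhood contains $\mu^{-1}O$ for some neighbourhood $O$ of $Z$. If an irreducible subvariety of $O$ is not contained in $Z$, apply (4) to a resolution of its strict transform. ∎

## 5. Valuations

Return to the setting of Theorem 3. Since $\Delta\ne0$, the $z_j$ are algebraically independent over $L$. For $K_0=\overline{L(z_1,\dots,z_n)}$, the same condition says that
$$\mathcal N^*_U\longrightarrow\Omega_{U/K_0}\quad\text{is an isomorphism.}\tag{5}$$
Fix an extension $v_0$ to $K_0$ of the valuation $-\deg_z$ of $L(z)$. A tilde will denote a residue field.

Call a valued subfield $(K,v)$ of $U$ *admissible* if the following hold:

* $K=\overline{K_0(g_1,\dots,g_r)}$ with $g_j\in F$, and $v$ extends $v_0$;
* the $g_j$ are units whose residues are algebraically independent over $\tilde K_0$.

By taking Gauss extensions, every admissible valuation extends to an admissible valuation of $U$. Geometrically, admissible valuations of $U$ describe components of the limit of the fibres of $z$ as $z\to\infty$. The next lemma says that each such component passes through a generic point of $X$.

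**Lemma 9.** *An admissible valuation of $U$ is trivial on $F$.*

*Proof.* The field $U$ is algebraic over $L(z,g)$, where $g=(g_1,\dots,g_q)$. Call a derivation $D$ *bounded* if $v(Du)\ge v(u)$ for all $u$. Boundedness passes from $L(z,g)$ to $U$. Indeed, after completion, a finite extension is an unramified extension followed by the extraction of a root of a uniformizer. Both steps preserve boundedness in residue characteristic zero.

Let $e_i$ extend $\partial_i|_L$ and kill $z$ and $g$. Put $e_i'=z_1\,\partial/\partial z_i$. These derivations are bounded. Since $\partial_ig=0$,
$$\partial_i=e_i+\sum_jS_{ij}e'_j,\qquad S_{ij}=\partial_iz_j/z_1 .$$
The matrix $S$ is symmetric, because the $\partial_i$ commute and $z_j=\partial_jh/h$. So $\Lambda=\{(a,Sa)\}\subset U^{2n}$ is Lagrangian. The reduction $\tilde\Lambda\subset\tilde U^{2n}$ of its lattice of integral vectors is also Lagrangian.

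If $(a,b)\in\Lambda$ is integral, then $D=\sum a_ie_i+\sum b_ie_i'=\sum a_i\partial_i$ is bounded. Hence $\sum a_iz_i=Dh/h$ has nonnegative valuation. Dividing by $z_1$ gives $\sum\tilde a_ic_i=0$, where $c_i$ is the residue of $z_i/z_1$. Therefore
$$(0,c)\in\tilde\Lambda^\perp=\tilde\Lambda .$$
So some $D$ in the span of the $\partial_i$ differs from the Euler derivation $\mathcal E=\sum z_i\,\partial/\partial z_i$ by a combination of the $e_i,e_i'$ with coefficients of positive valuation.

The derivation $\mathcal E$ induces zero on $\tilde U$, which is algebraic over $L(c,\tilde g)$. If $v(u)=j/k$, apply this to the unit $u^kz_1^j$. We find that $\mathcal Eu/u$ has residue $-v(u)$, and hence so does $Du/u$. For $u\in F^\times$ we have $Du=0$, so $v(u)=0$. ∎

We can thus regard $F$ as a subfield of $\tilde U$.

**Lemma 10.** *Let $(K,v)$ be admissible, $E\subset K\cap F$ a closed field, and $R$ a model over $E$. Let $\sigma:H\to\Omega^m_{R/E}$ be a map from a unipotent bundle whose image in $\Omega^m_{U/K}$ is nonzero. Then $v$ has an admissible extension to $U$ for which the image of $\sigma$ in $\Omega^m_{\tilde U/\tilde K}$ is nonzero.*

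*Proof.* The field $E$ is abstractly isomorphic to $\mathbb C$. Fix such an isomorphism, so that Lemma 8 applies to $R$.

Choose a finitely generated extension $k$ of $E$, with $\bar k=K$, which is algebraically closed in the compositum $k\cdot E(R)$. The valuation $v|_k$ is trivial on $E$, and its residue field has transcendence degree one less than $k$. It is therefore divisorial. Write $k=E(B)$ with $B$ smooth, so that $v$ is a multiple of the order along a prime divisor $B_0$.

Let $\mathcal Z\subset R\times B$ be the closed subvariety with function field $k\cdot E(R)$. After shrinking $B$, all components of $\mathcal Z|_{B_0}$ dominate $B_0$. They have relative dimension $r=\operatorname{trdeg}(U/K)$.

Suppose $\sigma$ vanishes on the fibre of $\mathcal Z$ over a general point of $B_0$. By Lemma 8 and properness, it vanishes on all fibres over a Euclidean open subset of $B$. It is then zero in $\Omega^m_{U/K}$, contrary to hypothesis. So $\sigma$ is nonzero on the general fibre of some component $\mathcal Z'\to B_0$.

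A divisor above $\mathcal Z'$ in the normalization of $\mathcal Z$ defines an extension of $v|_k$ to $k\cdot E(R)$. This field is linearly disjoint from $K$ over $k$. So this valuation and $v$ have a common extension to $U$. The extension is admissible, because some $r$ affine coordinates of $R$ are algebraically independent over $E(B_0)$ on $\mathcal Z'$.

By Lemma 9, $\mathcal Z'$ dominates $R$. The fields $\tilde U$ and $\tilde K$ are algebraic over $E(\mathcal Z')$ and $E(B_0)$ respectively, which gives the conclusion. ∎

## 6. Transversality survives in the limit

**Proposition 11.** *There is an admissible valuation of $U$ for which $\mathcal N^*_{\tilde U}\to\Omega_{\tilde U/\tilde K_0}$ is an isomorphism.*

*Proof.* Identify $\operatorname{Der}(U/K_0)$ with $\mathcal N_U$ by (5). Let $\mathcal W$ be the finite set of isomorphism classes of factors of $\mathcal N^*$.

We first slice by as many functions from the fields $F_W$ as possible. The remaining directions will form a tower to which Lemma 10 applies. At the end we remove the slicing.

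**Step 1. A maximal slicing.** Take $s\ge0$ maximal such that there exist
$$W_i\in\mathcal W,\qquad f_i\in F_{W_i},\qquad u_i\in(C_{W_i})_U\qquad(1\le i\le s)$$
with $\det(u_if_j)\ne0$. Write $C_i=C_{W_i}$. The $f_i$ are algebraically independent over $K_0$. Put
$$K_1=\overline{K_0(f_1,\dots,f_s)},$$
and let $\rho:\Omega_U\to\Omega_{U/K_1}$ be the projection. The kernel of $\rho$ on $\mathcal N^*_U$ has a basis $\theta_1,\dots,\theta_s$ dual to the $u_i$. On the common kernel $V\subset\mathcal N^*_U$ of the $u_i$, the map $\rho$ is an isomorphism.

Call a submodule $M\subset\mathcal N^*$ *tight* if, for each $i$, either $\theta_i\in M_U$ or $M\perp C_i$. In that case
$$M_U=(M_U\cap V)\oplus\langle\theta_i:\theta_i\in M_U\rangle.\tag{6}$$
Sums and intersections of tight submodules are tight. By (6), $\rho$ commutes with their intersections.

**Step 2. A tight special pair for each factor.** We claim that for every $W\in\mathcal W$ there is a special pair $(P_W,E_W)$, with $P_W$ normal and tight, such that
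$$P_W\subset M_W,\qquad F_W\subset E_W,\qquad \rho\big((P_W)_U\big)=\rho(U\Omega_{E_W}).\tag{7}$$

For $I\subset\{1,\dots,s\}$ put $C^I=(C_W+\sum_{i\in I}C_i)_U$. Call $I$ *saturated* if $\theta_i\perp C^I$ for all $i\notin I$. The full set is saturated, and intersections of saturated sets are saturated. Let $J$ be the smallest saturated set.

Given $f\in F_W$, consider the map
$$\mathcal N_U\to U^{s+1},\qquad u\mapsto(uf_1,\dots,uf_s,uf).$$
By maximality of $s$, we cannot choose linearly independent vectors, one from the image of each of $C_1,\dots,C_s,C_W$. Rado's theorem [Ra] then says that some subfamily of these images spans a space of dimension less than its number of members.

This subfamily includes the last member, since the $u_i$ have independent images. So for some $I$, the image of $C^I$ is spanned by the images of the $u_i$, $i\in I$. It follows that $I$ is saturated, and that every $u\in C^I$ killing $f_1,\dots,f_s$ also kills $f$. Since $J\subset I$, the space
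$$\mathcal G=C^J\cap\operatorname{Der}(U/K_1)$$
kills $f$. As $f$ was arbitrary, $\mathcal G$ kills $F_W$.

Apply Lemma 6 to $K_1$ and $M=M_W\cap\bigcap_{i\in J}M_{W_i}$, which is normal by (1). We obtain a special pair satisfying (7), with $P_W$ normal. For $i\in J$ we have $P_W\perp C_i$. For $i\notin J$ we have $\theta_i\in M_U\cap U\Omega_{K_1}\subset(P_W)_U$. So $P_W$ is tight.

**Step 3. A tower.** For $S\subset\mathcal W$ put
$$P_S=\bigcap_{W\in S}P_W,\qquad E_S=\bigcap_{W\in S}E_W,$$
with $P_\emptyset=\mathcal N^*$ and $E_\emptyset=F$. Each $P_S$ is tight and normal. By Lemma 5 it is defined over $E_S$. Since $\rho$ commutes with tight intersections, (7) gives
$$\rho\big((P_S)_U\big)=\rho(U\Omega_{E_S}).$$

Let $W$ be a factor of $P_S$. Then $W\notin S$ by Lemma 7(i). Also $W$ descends to $E_{W'}$ for every $W'\in S$, so $F_W\subset E_S$. With (7), this gives
$$F_W\subset E_{S\cup\{W\}}.\tag{8}$$

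List the subsets of $\mathcal W$ as $S_1,\dots,S_l$ in order of nonincreasing cardinality. Put $M_a=\sum_{b\le a}P_{S_b}$. Let $F_a$ be the closed field generated by $E_{S_1},\dots,E_{S_a}$, and put $K_a=\overline{K_1F_a}$. The module $M_1=P_{\mathcal W}$ has no factors, so it is zero. Hence $F_1\subset K_1$, and the notation is consistent. At the other end, $M_l=\mathcal N^*$ and $K_l=U$.

The tower has three properties.

* **(A)** $M_a$ is tight, integrable and defined over $F_a$, and $\rho((M_a)_U)=\rho(U\Omega_{K_a})$.
* **(B)** Each $M_a\cap M_{W_i}$ is defined over $F_a$. This follows from (1) and Lemma 5(a).
* **(C)** For $a\geq2$, every factor of $Q_a=M_a/M_{a-1}$ is trivial over $F_{a-1}$. Indeed it is a factor of $P_{S_a}$, so (8) and (2) apply.

**Step 4. Construction of the valuation.** For $a\ge2$, let $I_a$ be the set of $i$ with $\theta_i\in(M_a)_U\setminus(M_{a-1})_U$. These sets partition $\{1,\dots,s\}$. For $i\in I_a$, tightness gives $C_i\perp M_{a-1}$. So $C_i$ has an image $\bar C_i\subset Q_a^*$.

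Give $K_1$ an extension of the Gauss valuation in $f_1,\dots,f_s$. We construct successive admissible extensions to the $K_a$, together with vectors $w_i\in(C_i)_F$ for $i\in I_a$, with the following property:

**(D)** For every further admissible extension to $U$, the common kernel in $(Q_a)_{\tilde U}$ of the $w_i$, $i\in I_a$, injects into $\Omega_{\tilde U/\tilde K_{a-1}}$.

Suppose the valuation on $K_{a-1}$ has been chosen, and put $m=\operatorname{trdeg}(K_a/K_{a-1})$. By (A) and (6), $Q_a$ has rank $m+|I_a|$. The map $(Q_a)_U\to\Omega_{U/K_{a-1}}$ has rank $m$, and its kernel is spanned by the $\theta_i$, $i\in I_a$.

By (C), there is a model $R$ over $F_{a-1}$ on which all factors of $Q_a$ are trivial. On $R$, the bundle
$$H=\det Q_a\otimes\bigotimes_{i\in I_a}\bar C_i$$
is unipotent. The natural map $M_a|_R\to\Omega_{R/F_{a-1}}$ kills $M_{a-1}$. Contraction therefore gives
$$\sigma:H\longrightarrow\textstyle\bigwedge^mQ_a|_R\longrightarrow\Omega^m_{R/F_{a-1}}.$$
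Contracting with the $u_i$, $i\in I_a$, shows that the image of $\sigma$ in $\Omega^m_{U/K_{a-1}}$ is nonzero. Lemma 10 gives an admissible extension to $U$ for which its image in $\Omega^m_{\tilde U/\tilde K_{a-1}}$ is nonzero.

By (A) and (B), the generic fibres of $Q_a$ and $\bar C_i$ are defined over $F_a$. Take a generator of $\det Q_a$ defined over $F_a$. We can then choose $w_i\in(C_i)_F$, with images in $\bar C_i$ defined over $F_a$, so that the resulting contraction
$$\beta\in\Omega^m_{F_a/F_{a-1}}$$
is nonzero in $\Omega^m_{\tilde U/\tilde K_{a-1}}$.

In particular, $F_a$ contains $m$ elements whose residues are algebraically independent over $\tilde K_{a-1}$. So the restriction of the valuation to $K_a$ is admissible. We keep only this restriction. The form $\beta$ is nonzero in $\Omega^m_{\tilde K_a/\tilde K_{a-1}}$, and remains nonzero under every further extension. Since $\beta$ is the image of the determinant of the common kernel of the $w_i$, this proves (D).

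At $a=l$ we have an admissible valuation of $U$. Let $V'\subset\mathcal N^*_{\tilde U}$ be the common kernel of $w_1,\dots,w_s$. Then
$$V'\longrightarrow\Omega_{\tilde U/\tilde K_1}\quad\text{is injective.}\tag{9}$$
Indeed, given $0\neq\mu\in V'$, apply (D) to the least $a$ with $\mu\in(M_a)_{\tilde U}$.

**Step 5. Removing the slicing.** Both $\mathcal N^*_{\tilde U}$ and $\Omega_{\tilde U/\tilde K_0}$ have dimension $q$. Suppose the map between them has a nonzero kernel. Apply Lemma 6 in the field $\tilde U$, with $K=\tilde K_0$ and $M=\mathcal N^*$. We get a special pair $(P,E)$ such that $P_{\tilde U}$ contains that kernel. By the last assertion of that lemma,
$$\operatorname{trdeg}(\tilde K_0E/\tilde K_0)<\operatorname{rank}P.\tag{10}$$

Let $I=\{i:F_{W_i}\subset E\}$. For $i\notin I$, Lemma 7(ii) gives $w_i\perp P$. Hence $P_{\tilde U}\cap V'$ has dimension at least $\operatorname{rank}P-|I|$. As $P_F\subset F\Omega_E$, (9) yields
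$$\operatorname{trdeg}(\tilde K_1E/\tilde K_1)\ge\operatorname{rank}P-|I|.$$
The elements $f_i$, $i\in I$, lie in $E\cap\tilde K_1$ and are algebraically independent over $\tilde K_0$. Therefore $\operatorname{trdeg}(\tilde K_0E/\tilde K_0)\ge\operatorname{rank}P$, contradicting (10). ∎

## 7. Proof of Theorem 3

Take the valuation of Proposition 11, with $g_1,\dots,g_q$ as in the definition of admissibility. It is trivial on $L$ by construction and on $F$ by Lemma 9. Let $\tau$ generate $\det\mathcal N^*_F$. By the definition of $\Delta$, there is a generator $\nu$ of $\Omega_F^{n+q}$ with
$$\tau\wedge dz_1\wedge\dots\wedge dz_n=\Delta\,\nu\qquad\text{in }\Omega^{n+q}_{U/L}.$$

Evaluate this identity on the bounded derivations
$$\partial/\partial g_1,\dots,\partial/\partial g_q,\quad z_1\,\partial/\partial z_1,\dots,z_n\,\partial/\partial z_n .$$
The value of $\nu$ has nonnegative valuation, since $v$ is trivial on $F$. The left side is
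$$z_1\cdots z_n\;\tau(\partial/\partial g_1,\dots,\partial/\partial g_q).$$
The $\partial/\partial g_j$ induce a basis of $\operatorname{Der}(\tilde U/\tilde K_0)$, so the last factor is a unit by Proposition 11. Hence $v(\Delta)\le-n<0$. This proves Theorem 3, and with it Theorem 1. ∎
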